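\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\oM}{\overline{M}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

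\title{Lens Rigidity and Tensor Tomography with Arbitrary Trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a compact manifold of dimension at least three with strictly convex boundary, no conjugate points, and $\pi_1(M,\p M)=0$. We prove that $(M,g)$ is lens rigid in the Gevrey category, and that in the smooth category its X-ray transform is solenoidally injective on tensors of every order. Nothing is assumed about the trapped set or the curvature. Both results have consequences for asymptotically hyperbolic manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n$ with strictly convex boundary. Its \emph{lens data} consist of the induced metric on $\p M$ and, for each geodesic entering $M$, its length (possibly infinite) and its exit vector. The lens rigidity problem asks whether these data determine $(M,g)$. The linearized problem concerns the X-ray transform of a symmetric $m$-tensor,
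\[
I_mf(\gamma)=\int f(\dot\gamma,\dots,\dot\gamma)\,dt,
\]
over geodesics with both endpoints on $\p M$. One calls $I_m$ \emph{s-injective} if every smooth $f$ in its kernel is the symmetrized covariant derivative of a tensor vanishing on $\p M$ (for $m=0$, if $f=0$).

These questions go back to Michel \cite{Mic}. Rigidity is known for simple surfaces \cite{PU}, for nearly flat metrics \cite{BI}, and for analytic metrics \cite{LSU,Var,GGJ}. For $n\ge3$, the method of Uhlmann and Vasy \cite{UV} gives s-injectivity and lens rigidity when $M$ is swept out by strictly convex hypersurfaces \cite{SUV1,SUV2}. Eptaminitakis and Graham \cite{EG} carried the local theorem of \cite{UV} to the boundary at infinity of an asymptotically hyperbolic (AH) manifold, and noted that a convex foliation then gives a global result. Such foliations need not exist even on simple manifolds \cite{Lam}. Recently s-injectivity was proved on all simple manifolds in \cite{TT}; for surfaces see also \cite{LR}.

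Much less is known when some geodesics are trapped, as happens whenever $\pi_1(M)\neq0$. A strictly convex foliation cannot sweep across a closed geodesic, and in a convex co-compact hyperbolic manifold it cannot enter the convex core. If the trapped set is hyperbolic and there are no conjugate points, then $I_0$ and $I_1$ are s-injective, and so is $I_m$ in nonpositive curvature (\cite{Gui}, and \cite{GGSU} for AH manifolds). For the nonlinear problem with $n\ge3$, apart from analytic metrics and convex foliations, the results closest to ours are the rigidity of the flat $D^k\times S^1$ \cite{Cro} and the local theorem \cite{CGL}, which compares nearby metrics. Our main result is global and places no condition on the trapped set.

A function is \emph{Gevrey} if for some $s>1$ it satisfies $|\p^\alpha u|\le C^{|\alpha|+1}\alpha!^s$ on compact sets. These classes contain partitions of unity, so they have no unique continuation property. We call a smooth Riemannian manifold Gevrey if its interior has a Gevrey atlas in which the metric is Gevrey.

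\begin{theorem}\label{thm:main}
Let $(M,g)$ and $(M',g')$ be compact connected Gevrey manifolds of dimension $n\ge3$ with strictly convex boundary $\p M=\p M'$ and the same lens data. Assume that $g$ has no conjugate points and $\pi_1(M,\p M)=0$. Then there is an isometry $M\to M'$ fixing the boundary.
\end{theorem}

\begin{theorem}\label{thm:linear}
Let $(M,g)$ be a compact connected smooth manifold of dimension $n\ge3$ with strictly convex boundary, no conjugate points, and $\pi_1(M,\p M)=0$. Then $I_m$ is s-injective for every $m\ge0$.
\end{theorem}

\noindent
In Theorem~\ref{thm:main} the data are not marked by homotopy classes, the metrics need not be close, and neither the topology nor the conjugate points of $M'$ are restricted.

The condition $\pi_1(M,\p M)=0$ is the one used for analytic metrics in \cite{LSU,GGSU}. It says that the universal cover $\tM$ has connected boundary. Since $\tM$ is contractible, duality identifies $\widetilde H_0(\p\tM)$ with $H^{n-1}(\pi_1M;\mathbb Z\pi_1M)$. So the condition holds unless $\pi_1M$ has the largest possible cohomological dimension, $n-1$. It holds for balls, for handlebodies, and for convex co-compact hyperbolic manifolds with connected domain of discontinuity. We do not treat cohomological dimension $n-1$, and we do not know whether Theorem~\ref{thm:main} holds for merely smooth metrics.

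We refer to \cite{EG,GGSU} for the terminology in the next statement.

\begin{corollary}\label{cor:AH}
Let $(M,g)$ be an AH manifold of dimension at least $3$ without conjugate points and with $\pi_1(\oM,\p\oM)=0$.
\begin{enumerate}
\item If $g$ is even mod $O(\rho^5)$, then the X-ray transform is injective on $C^\infty(M)\cap\rho^{3/2}L^2(\oM)$.
\item Let $(M',g')$ be an AH manifold which coincides with $(M,g)$ near infinity and has the same scattering map and renormalized lengths. If both are Gevrey, they are isometric.
\end{enumerate}
\end{corollary}

The proof uses only a connected family of geodesics without conjugate points. It therefore also extends Croke's theorem \cite{Cro}, in the Gevrey category, from $S^1$ to an arbitrary closed factor.

\begin{theorem}\label{thm:product}
Let $Z$ be a closed connected Gevrey manifold of positive dimension and let $k\ge2$. Let $N'$ be a complete connected Gevrey manifold which coincides with $Z\times\R^k$ outside compact sets. Suppose that an unbounded geodesic of $Z\times\R^k$ and a geodesic of $N'$ which agree for $t\ll0$ always agree for $t\gg0$. Then $N'$ is isometric to $Z\times\R^k$.
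\end{theorem}

We continue the isometry through the space of geodesics instead of through $M$. Trapped geodesics are never met, because the others already form a connected family. If the continuation stops, we find a geodesic along which it fails at exactly one point. The idea of isolating such a geodesic is taken from the linear argument of \cite{TT}, whose local results may well give another route to Theorem~\ref{thm:linear}.

What remains is a local problem in which the known region is convex in only one direction and only geodesics near that direction are available. This problem is severely ill-posed, so the nonlinear terms cannot be treated as errors. We include the powers of the unknown, up to a high order, as new unknowns (Carleman linearization); this is where Gevrey regularity is needed. The resulting system is studied on the frame bundle. There we use holomorphic integrating factors as in \cite{PSU}, and loop group factorization to make the system unitary as in \cite{PS}.

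In Section~\ref{sec:prop} we reduce the nonlinear results to a local statement, Proposition~\ref{prop:local}. Section~\ref{sec:local} derives it from an estimate, Proposition~\ref{prop:step}. Section~\ref{sec:frame} sets up the linear system and Section~\ref{sec:half} proves an energy inequality for it. In Section~\ref{sec:step} we apply the inequality twice to prove Proposition~\ref{prop:step}, and we prove Theorem~\ref{thm:linear}.

Throughout, $X$ is the geodesic vector field and $\pi$ is the projection to the base. We fix one Gevrey index $s$ for all objects. We use freely that this class is closed under composition, implicit functions and flows \cite{Kom}.

\section{Propagation Through Families of Geodesics}\label{sec:prop}

Let $N$, $N'$ be Gevrey manifolds without boundary of dimension $n\ge3$. A \emph{conjugacy} is a Gevrey map $\Phi$ from an open subset of $SN$ to $SN'$ with $d\Phi(X)=X'$. It is \emph{geometric} at $(x,v)$ if near $(x,v)$ it is the differential of a local isometry. The germ of that isometry at $x$ is locally constant in $v$. A geodesic segment is \emph{matched} if $\Phi$ is geometric at all of its tangent vectors. For compact segments this is an open condition.

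\begin{proposition}\label{prop:local}
Let $g,g'$ be Gevrey metrics and $r$ a Gevrey function near $0\in\R^n$. Let $v_0$ be a unit vector at $0$, and assume
\[
r(0)=0,\qquad dr(0)\ne0,\qquad dr(v_0)=0,\qquad \nabla^2r(v_0,v_0)<0 .
\]
Suppose $g=g'$ on $\{r\le0\}$. Then a conjugacy defined near $(0,v_0)$ which is the identity over $\{r\le0\}$ is geometric at $(0,v_0)$.
\end{proposition}

We assume this proposition for the rest of the section.

\begin{proposition}\label{prop:closed}
Let $\gamma:[0,T]\to N$ be a geodesic without conjugate points. Let $\Phi$ be a conjugacy defined near $\dot\gamma([0,T])$ and geometric at $\dot\gamma(0)$ and $\dot\gamma(T)$. If $\gamma$ is a limit of matched segments, then it is matched.
\end{proposition}

\begin{proof}
Parametrize the nearby orbits by $(t,a)\in[0,T]\times A$, with $A\subset\R^{2n-2}$ a ball. Take $A$ so small that they have no conjugate points and $\Phi$ is geometric at their ends. The set $\Sigma$ of unmatched $a$ is closed in $A$. If $\gamma$ is not matched, then $\Sigma$ is nonempty and proper, so some open ball in $A\setminus\Sigma$ has a boundary point $a_0\in\Sigma$. Write this ball as $\{h>0\}$ with $h$ quadratic, and regard $h$ as a flow-invariant function. From now on $\gamma$ denotes the geodesic $a_0$, and $F\subset(0,T)$ is the nonempty compact set of times at which $\Phi$ is not geometric along it.

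We claim that at a boundary point $t_1$ of $F$, the covector $dh$ annihilates the vertical space. Otherwise $h$ can be used as a fiber coordinate near $\dot\gamma(t_1)$, and $\{h>0\}$ has nonempty connected fibers there. Hence $\Phi=d\psi$ on $\{h>0\}$ for a single isometry $\psi$ defined on a full neighborhood of $\gamma(t_1)$. Choose $t_2\notin F$ close to $t_1$. Near $\dot\gamma(t_2)$, $\Phi$ is the differential of an isometry, and this isometry must be $\psi$. Both $\Phi$ and $d\psi$ commute with the flows, so they also agree near $\dot\gamma(t_1)$. This contradicts $t_1\in F$.

Since there are no conjugate points, the vertical spaces at two different times span $T_{a_0}A$. As $dh\neq0$, the set $F$ has only one boundary point, so it is a single point. Shift time so that $F=\{0\}$, and put $(x_0,v_0)=\dot\gamma(0)$. There $dh=\pi^*\xi$, with $\xi\ne0$ and $\xi(v_0)=0$.

Extend $\xi$ to a parallel vector field along $\gamma$. From $Xh=0$, the vertical derivative of $h$ at $\dot\gamma(t)$ in the direction $\xi$ is $-t|\xi|^2+O(t^2)$. Let $v_\kappa(t)$ be the unit vector in the direction $\dot\gamma(t)-\kappa t\xi$. Then
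\begin{equation}\label{eq:h}
h(v_\kappa(t))=\kappa t^2|\xi|^2+O(\kappa|t|^3+\kappa^2t^2).
\end{equation}
Fix a small $\kappa_0>0$, extend $v_{\kappa_0}$ to a Gevrey unit vector field $\sigma_0$ near $x_0$, and set
\[
r(x)=-h(x,\sigma_0(x)),\qquad \psi(x)=\pi\Phi(x,\sigma_0(x)).
\]
By \eqref{eq:h}, $r$ satisfies the hypotheses of Proposition~\ref{prop:local}. The map $\psi$ is a local isometry on $\{r<0\}$, so by continuity it is a diffeomorphism near $x_0$. Use it to identify $N'$ with $N$ locally. Then $g=g'$ on $\{r\le0\}$.

Fix a small $t_1>0$. By \eqref{eq:h}, $\Phi$ is geometric at $v_\kappa(\pm t_1)$ for all $0\le\kappa\le\kappa_0$. The associated germ is the identity for $\kappa=\kappa_0$, so $\Phi$ is the identity near $\dot\gamma(\pm t_1)$. Now let $(x,v)$ be close to $(x_0,v_0)$, with $r(x)\le0$. Since $r$ is concave along its geodesic, in one time direction that geodesic stays in $\{r\le0\}$ until it is near $\dot\gamma(\pm t_1)$. This segment is a geodesic for both metrics, so $\Phi(x,v)=(x,v)$. Proposition~\ref{prop:local} now gives $0\notin F$, a contradiction.
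\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use \cite[Theorem 1.1]{SUV2}: if $n\ge3$, the boundary is strictly convex at $p$ for two metrics, and their boundary distance functions agree near $(p,p)$, then the metrics are isometric near $p$ by a map fixing the boundary. By convexity the lens data determine the boundary distances, so this applies at every $p$. The local isometries are the identity in boundary normal coordinates. Hence they patch to an isometry $\psi_0$ of collars, which is Gevrey in the interior since it is linear in normal coordinates.

Let $\cW$ be the open set of interior unit vectors whose backward geodesic reaches $\p M$. Define $\Phi(\dot\gamma(t))=\dot\gamma'(t)$ on $\cW$, where $\gamma$ and $\gamma'$ enter $M$ and $M'$ at time $0$ with the same vector. This is a conjugacy. It equals $d\psi_0$ near the start of each geodesic. By equality of the lens data, it also equals $d\psi_0$ near the end of each geodesic which exits.

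Convexity and the absence of conjugate points imply that two points of $\tM$ are joined by a unique geodesic, depending continuously on them (see e.g.\ \cite[Section 2]{GM}). So the set of boundary-to-boundary geodesics of $M$ is a continuous image of $\p\tM\times\p\tM\setminus\diag$, and is connected. Those which are matched in the interior form an open subset, which is closed by Proposition~\ref{prop:closed}. It contains the short geodesics in the collar. Hence all are matched.

Since $SM$ has finite volume, almost every entering geodesic exits. Thus $\Phi$ is geometric on a dense subset of $\cW$, and the vertical derivative of $\pi\Phi$ vanishes on all of $\cW$. Each fiber of $\cW$ is a continuous image of $\p\tM$, hence nonempty and connected. So $\pi\Phi=\psi\circ\pi$ for a smooth map $\psi$, which is a local isometry by density. It equals $\psi_0$ near $\p M$ and maps the interior to the interior. Therefore $\psi:M\to M'$ is a covering, and it has one sheet because it is bijective on the boundary.
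\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AH}]
For small $\e$ the set $\{\rho\ge\e\}$ is strictly convex, and a geodesic leaving it goes to infinity without returning \cite[Section 2]{GGSU}. For (1), a function in the kernel vanishes near infinity by \cite[Theorem 1]{EG}, and we apply Theorem~\ref{thm:linear} to $\{\rho\ge\e\}$. For (2), the two sets $\{\rho\ge\e\}$ have the same lens data, and we apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $\cW$ be the set of unit vectors of $Z\times\R^k$ whose $Z$-component has length less than $a$. Define $\Phi$ on $\cW$ by matching geodesics for $t\ll0$. For small $a$, these geodesics have no conjugate points within a fixed large compact set. They form a connected family, and those which stay far out are matched. By Proposition~\ref{prop:closed} all are matched. The fibers of $\cW$ are connected since $k\ge2$, so $\Phi=d\psi$ for a local isometry $\psi:Z\times\R^k\to N'$. This map is a covering and is the identity outside a compact set, so it has one sheet.
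\end{proof}

\section{Local Rigidity}\label{sec:local}

We now work in the setting of Proposition~\ref{prop:local}. Let $q$ be a small positive multiple of $r+a|x|^2$. We take $a>0$ so small that $\nabla^2q(v_0,v_0)<0$, and the multiple so small that $|dq|\le1/2$. For small $b$, the set $\{r\ge0,\ q\le b\}$ is compact and close to $0$.

Choose a Gevrey unit vector field $\sigma$ tangent to the level sets of $q$, with $\sigma(0)=v_0$. The map $x\mapsto\pi\Phi(x,\sigma(x))$ is the identity on $\{r\le0\}$, so it is a diffeomorphism near $0$. After pulling back $g'$, we may assume it is the identity.

Extend $\Phi$ by homogeneity to a double cone about $\pm v_0$, and write
\[
\Phi(x,v)=(x+\omega,v+\dot\omega),\qquad \zeta=(\omega,\dot\omega).
\]
Then $\omega$ and $\dot\omega$ are homogeneous in $v$ of degrees $0$ and $1$, and $\omega(x,\sigma(x))=0$. If $\Gamma,\Gamma'$ are the Christoffel symbols, then
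\begin{equation}\label{eq:zeta}
X\omega=\dot\omega,\qquad X\dot\omega=\Gamma(x)(v,v)-\Gamma'(x+\omega)(v+\dot\omega,v+\dot\omega).
\end{equation}
Put $f=\Gamma-\Gamma'$ and
\[
L(b)=-\log\sup_{q\le b}|f|.
\]
The function $L$ is nonincreasing and $L(0)=\infty$. Since $f$ vanishes to infinite order on $\{r=0\}$, we have $L(b)/\log(1/b)\to\infty$ as $b\to0$.

A geodesic with direction near $\pm v_0$, followed in the direction in which $q$ does not increase, stays in $\{q\le b\}$ and soon reaches $\{r\le0\}$. So Gronwall's inequality gives, for unit vectors near $(0,\pm v_0)$,
\begin{equation}\label{eq:gronwall}
|\zeta|\le Ce^{-L(b)}\quad\text{over }\{q\le b\}.
\end{equation}

The following estimate will be proved in Section~\ref{sec:step}.

\begin{proposition}\label{prop:step}
There exist $C_0>1$ and $\theta\in(0,1)$ such that for all sufficiently small $b\ge0$ and $\ell>0$, and all $\La\ge\ell^{-C_0}$,
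\[
L(b)\ge\La^2\ \text{ and }\ L(b+\ell)\ge C_0\log\La\quad\Longrightarrow\quad L(b+\ell^{C_0})\ge\La^{2\theta}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take $b=0$ and $\La=\ell^{-N}$. Since $N$ is arbitrary, $L(\ell)$ grows faster than every power of $1/\ell$. Next take $b=0$ and $\La=\exp(L(\ell)/C_0)$. This shows that for every $N$, we have $L(\ell)\ge\exp(\ell^{-N})$ when $\ell$ is small.

Suppose now that $0<\ell<b$ are small and
\begin{equation}\label{eq:ind}
L(b)\ge\exp(\ell^{-C_0-1}).
\end{equation}
Put $\La_j=\exp(\theta^jL(b)/C_0)$. For $j\le\ell^{-C_0}$, \eqref{eq:ind} gives $\La_j\ge\exp\sqrt{L(b)}\ge\ell^{-C_0}$. Starting from $L(0)=\infty$, Proposition~\ref{prop:step} gives inductively $L(j\ell^{C_0})\ge\La_j^2$, as long as $(j-1)\ell^{C_0}+\ell\le b$. Hence
\[
L(b-\ell)\ge\exp\sqrt{L(b)} .
\]
In particular \eqref{eq:ind} holds with $(b,\ell)$ replaced by $(b-\ell,\ell/2)$.

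By the first paragraph, \eqref{eq:ind} holds for small $b$ and $\ell=b/4$. Iterating gives $L(b/2)=\infty$. By \eqref{eq:gronwall}, $\Phi$ is the identity near $(0,v_0)$. Since it maps $g$-unit vectors to $g'$-unit vectors, $g=g'$ near $0$.
\end{proof}

\section{A Linear System on the Frame Bundle}\label{sec:frame}

Assume the hypotheses of Proposition~\ref{prop:step}. The letters $C,c$ denote positive constants independent of $b,\ell,\La$ and $C_0$. The constant $C_0$ is chosen last, so any fixed power of $1/\ell$ is at most a small power of $\La$.

We often use interpolation in the following form. Suppose a function on a ball of radius at least $\La^{-C}$ has each $C^k$ norm bounded by a power of $\La$, and has $L^2$ norm at most $e^{-a}$. Then each $C^k$ norm is at most $e^{-a/2}$ times a power of $\La$.

Let $\cP$ be the bundle of $g$-orthonormal frames $e=(x;e_1,\dots,e_n)$. Let $H_1,H_2$ be the standard horizontal fields in the directions $e_1,e_2$, and let $V_{ij}$ generate the rotation of $e_i$ toward $e_j$. These fields preserve the natural volume. The bracket $[H_1,H_2]$ is a combination of the $V_{ij}$ with bounded coefficients, and $[V_{1j},V_{2j}]=\pm V_{12}$ for $j\ge3$. All our functions on $\cP$ will depend only on $(x,e_1,e_2)$.

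We regard a function $u(x,v)$ as the function $u(x,e_1+we_2)$ of $(e,w)\in\cP\times\R$. Then $X$ becomes $H_1+wH_2$. If $u$ is homogeneous of degree $k$, the chain rule gives
\begin{equation}\label{eq:john}
(V_{2j}-wV_{1j})u=0\quad(j\ge3),\qquad \big(V_{12}-(1+w^2)\p_w+kw\big)u=0 .
\end{equation}

Set $\e=\La^{-2s-2}$ and $d=\lfloor\La\rfloor$. For $C_0$ large, $|f|$ and $|\zeta|$ are at most $\e^{9}$ over $\{q\le b+\ell\}$. Define
\[
U=\bigoplus_{j=1}^d(\zeta/\e)^{\otimes j}\ \in\ \cH=\bigoplus_{j=1}^d(\C^{2n})^{\otimes j}.
\]
Let $\mathsf k$ be the operator on $\cH$ which counts the factors $\dot\omega$. Then $U$ satisfies \eqref{eq:john} with $k=\mathsf k$.

Expand the right side of \eqref{eq:zeta} in powers of $\zeta$ to order $d$. The $k$-th coefficient is polynomial in $v$, and for $|v|=1$ it has norm at most $C^kk!^{s-1}$ if $k\ge1$. The constant term is $(0,f(v,v))$. The product rule gives
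\begin{equation}\label{eq:U}
XU=\cA U+F+E.
\end{equation}
Here $\cA$ and $F$ are polynomials in $v$ of degree at most $2$, and $E$ collects the Taylor remainder and all terms of degree greater than $d$ in $\zeta$. Whenever $|\zeta|\le\e^8$ and $|v|\le\La$, we have $|E|\le\La^{-\La/2}$. By interpolation, any fixed number of derivatives of $E$ are $O(\La^{-\La/5})$.

Let $\C_+$ be the upper half-plane. Call a function of $w$ \emph{regular} if it is holomorphic in $\C_+$ and smooth on the closed disc $\overline{\C_+}\cup\{\infty\}$. Let $O(e,w)$ be a scalar function such that $\log O$ is regular with $C^2$ norm at most $\La$, and such that for real $w$, $|O|$ is annihilated by $X$ and by each $V_{2j}-wV_{1j}$.

\begin{lemma}\label{lm:gauge}
There is a smooth matrix function $B(e,w)$, independent of $\La$ and with $B^{\pm1}$ regular, with the following property. Put $D=\diag(1,w+i)$ on $\C^n\oplus\C^n$, let $\alpha\in\{\La,\La^{-1}\}$, and set
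\[
\cB=O\bigoplus_{j=1}^d(\alpha BD^{-1})^{\otimes j}.
\]
Then conjugation by $\cB$ takes the operators $X-\cA$, $V_{2j}-wV_{1j}$ and $V_{12}-(1+w^2)\p_w+\mathsf kw$ to
\begin{equation}\label{eq:ops}
\nabla_1+w\nabla_2-(w+i)\cN,\qquad \nabla_{2j}-w\nabla_{1j},\qquad V_{12}-(1+w^2)\p_w-a_0 .
\end{equation}
Here $\nabla_k=H_k-a_k$ and $\nabla_{kj}=V_{kj}-a_{kj}$ for $k=1,2$, with $a_k,a_{kj}$ skew-Hermitian and independent of $w$. The functions $\cN$, $a_0$ and $(w+i)^{-1}\cB F$ are regular, and $|\cN|\le1$. Each of
\begin{equation}\label{eq:coeff}
a_0,\quad a_k,\quad a_{kj},\quad [\nabla_1,\nabla_2]-[H_1,H_2],\quad[\nabla_{1j},\nabla_{2j}]-[V_{1j},V_{2j}]
\end{equation}
has norm at most $C\La$.
\end{lemma}

\begin{proof}
Let $A(x,v)$ be the linear part in $\zeta$ of the right side of \eqref{eq:zeta}. Solve $X\zeta=A\zeta$ along a geodesic, and evaluate $|\omega|^2+|\dot\omega|^2/|v|^2$ at its point closest to $0$. This defines a positive form $G(x,v)$ on the initial value $\zeta$, which is conserved by the linear equation. By homogeneity, $D^*GD$ is smooth on the circle $\R\cup\{\infty\}$.

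By \cite[Theorem 8.1.1]{PrS}, a smooth loop in $GL(2n,\C)$ is the product of a based unitary loop and a loop extending holomorphically and invertibly to the disc, and the factors depend smoothly on the loop. Applying this to $(D^*GD)^{1/2}$ gives $D^*GD=B^*B$.

Conjugation by $BD^{-1}$ takes $X-A$ to $X-a$, where
\[
a=(XB)B^{-1}+BD^{-1}ADB^{-1}.
\]
Conservation of $G$ says that $a$ is skew-Hermitian for real $w$. By homogeneity, $a/(w+i)$ is regular. So Schwarz reflection and Liouville's theorem give $a=a_1+wa_2$ with $a_1,a_2$ skew-Hermitian. The same argument applies to $V_{2j}-wV_{1j}$, which annihilates $D^*GD$. It also applies to the scalar factor $O$.

For the third operator, conjugation by $D^{-1}$ replaces the term $w\diag(0,1)$ by $i\diag(0,1)$. The terms produced by $B$ and $O$ are regular, because $(1+w^2)\p_w$ preserves regular functions. Passing to the $j$-th tensor power is a Lie algebra homomorphism of norm at most $j\le\La$. This gives the bounds on \eqref{eq:coeff}.

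The remaining Taylor coefficients make up $(w+i)\cN$. By homogeneity, each becomes $w+i$ times a regular function after conjugation. With $\e'=\e/\alpha$,
\[
|\cN|\le \frac{Cd}{\e'}\Big(|f|+\sum_{k=2}^d(C\La^{s-1}\e')^k\Big)\le1.\qedhere
\]
\end{proof}

\section{An Energy Inequality}\label{sec:half}

In this section $\La\ge1$ and $K\ge10$ are arbitrary, and $\lesssim$ means inequality up to a factor $CK^C$. No constant depends on $\dim\cH$.

We consider $\cH$-valued functionals of the form
\[
\cU(\varphi)=\int_\R u_0\varphi\,dw+\iint_{\C_+}u_1\varphi\,dA,
\]
acting on functions $\varphi$ which are holomorphic in $\C_+$ and smooth up to $\R$. The densities $u_0,u_1$ are smooth and supported in $|w|\le K$, and $u_1$ vanishes to infinite order on $\R$. Such functionals can be multiplied by holomorphic functions, and we set $(\p_w\cU)(\varphi)=-\cU(\varphi')$. Under the transform $\widehat\cU(\eta)=\cU(e^{-i\eta w})$, multiplication by $w$ becomes $i\p_\eta$, and $\p_w$ becomes $i\eta$.

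Put $N(\cU)=\|u_0\|_{C^9}+\sup|u_1|(\Im w)^{-9}$. If the supports lie in $|w|\le R$, where $R\ge1$, then
\begin{equation}\label{eq:env}
|\cU(\varphi e^{-i\eta w})|\le CR^CN(\cU)\,\|\varphi\|_{C^9(|w|\le R)}\,(1+|\eta|)^{-9}e^{2R\eta_+}.
\end{equation}
If $a$ is regular and operator-valued, and $\nu\ge0$ is nonincreasing, then
\begin{equation}\label{eq:toep}
\int|\widehat{a\cU}|^2\nu\,d\eta\le\sup|a|^2\int|\widehat\cU|^2\nu\,d\eta .
\end{equation}
Indeed, it suffices to take $\nu=1_{(-\infty,t)}$. Then the integral on the right is a fixed multiple of the squared norm of $\cU$ as a functional on $e^{-itw}H^2(\C_+;\cH^*)$, and multiplication by the transpose of $a$ preserves that space.

Write $\jb\eta=(\La^2+\eta^2)^{1/2}$ and define
\[
\mu(\eta)=\La^{-1}(\jb\eta-\eta)\,e^{-\eta_+^2/\La}.
\]
Then $\mu\ge1$ for $\eta\le0$, and $\jb\eta\mu$ is decreasing. Moreover
\[
-\mu'\ge\frac{\mu}{\jb\eta},\qquad \int_\eta^\infty\mu\le C\jb\eta\mu,\qquad\big|\big(\log\jb\eta^k\mu\big)''\big|\le\frac C\La\quad(0\le k\le2).
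\]
Let $\tau$ be a smooth real function on an open subset of $\cP$ of bounded volume, with $|\tau|\le K\La$. We use the norm
\[
\|u\|^2=\int_\cP\int_\R|u(e,\eta)|^2\,\mu(\eta-\tau(e))\,d\eta\,de .
\]
Note that $\jb\eta\lesssim\jb{\eta-\tau}\lesssim\jb\eta$. We first need a weighted Bernstein inequality.

\begin{lemma}\label{lm:bern}
If $N(\cU)\lesssim e^{K\La}$ for each $e$, then $u=\widehat\cU$ satisfies
\[
\|\jb\eta^k\p_\eta u\|\lesssim\|\jb\eta^ku\|+e^{-\La},\qquad0\le k\le1 .
\]
\end{lemma}

\begin{proof}
Fix $e$ and write $e^{G(\eta)}=\jb{\eta-\tau}^k\mu(\eta-\tau)^{1/2}$, so that $|G''|\le C'/\La$. By \eqref{eq:env}, the region $\eta-\tau\ge K^3\La$ contributes $\lesssim e^{-\La}$. Elsewhere $y=G'(\eta)$ satisfies $|y|\le2K^3$.

Let $k_*$ be a Schwartz function whose Fourier transform is $1$ on $[-1,1]$. Put $K'=C''K^3$ with $C''$ large, and
\[
k_0(t)=K'k_*(K't)e^{-C't^2/\La},\qquad \varphi(w)=\int k_0(t)e^{itw}\,dt.
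\]
Then $\varphi$ is the convolution of a Gaussian with a bounded function equal to $1$ on $[-K',K']$. So $|\varphi-1|\le Ce^{-c\La K'^2}$ for complex $|w|\le K'/4$. We have
\[
u'(\eta)-\int\big(k_0(t)e^{-yt}\big)'u(\eta-t)\,dt=\cU\big(-iw(1-\varphi(w+iy))e^{-i\eta w}\big).
\]
By \eqref{eq:env}, the right side contributes $\lesssim e^{-\La}$ if $C''$ is large. For the integral, use $G(\eta)-yt\le G(\eta-t)+C't^2/2\La$ together with
\[
\int(|k_0'|+2K^3|k_0|)\,e^{C't^2/2\La}\,dt\lesssim1,
\]
and apply Young's inequality.
\end{proof}

\begin{lemma}\label{lm:energy}
Consider operators of the form \eqref{eq:ops}, with $|\cN|\le1$ and with the quantities \eqref{eq:coeff} bounded by $K\La$. Let $\cU$ depend smoothly on $e$ with compact support, and assume $N(\cU),N(\nabla_{1j}\cU)\le e^{K\La}$. Let $\cG_1$, $\cG_j$ $(j\ge3)$ and $\cG_2$ be the results of applying these operators to $\cU$, in the order listed. Suppose that on the support of $\cU$,
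\[
H_2\tau=0,\qquad H_1^2\tau\ge\kappa>0,\qquad|V_{ij}\tau|\le\tau_1 .
\]
Put $u=\widehat\cU$ and $\cE=e^{-\La}+\sum_j\|\jb\eta\widehat\cG_j\|$. Then
\[
\|u\|\le\cE+CK^C\kappa^{-1}\big(\tau_1\|u\|+\|\jb\eta u\|\big).
\]
\end{lemma}

\begin{proof}
We may assume $\cE\le\|u\|$. Put $S=\tau_1\|u\|+\|\jb\eta u\|$. We first show that all vertical derivatives of $u$ are $\lesssim S$. The equation for $\cG_2$, with \eqref{eq:toep} and Lemma~\ref{lm:bern}, gives $\|V_{12}u\|\lesssim\|\jb\eta u\|$.

Fix $j\ge3$ and write $Y=\nabla_{1j}$, $Z=\nabla_{2j}$. Then
\begin{equation}\label{eq:YZ}
Zu-i\p_\eta Yu=\widehat\cG_j ,
\end{equation}
so $\|Zu\|\lesssim\|Yu\|+\|u\|$ by Lemma~\ref{lm:bern}. Let $\mu_1=\int_{\eta-\tau}^\infty\mu$. Take the unweighted $L^2$ product $(\cdot,\cdot)$ of \eqref{eq:YZ} with $i\mu_1Yu$. Taking real parts and integrating by parts gives
\[
\|Yu\|^2=i\big(\mu_1[Y,Z]u+(V_{1j}\mu_1)Zu-(V_{2j}\mu_1)Yu,\,u\big)-2\Re\big(\widehat\cG_j,i\mu_1Yu\big).
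\]
Now $\mu_1\lesssim\jb\eta\mu(\eta-\tau)$ and $|V_{kj}\mu_1|\le\tau_1\mu(\eta-\tau)$. Also $[Y,Z]=\pm V_{12}+O(K\La)$. Hence $\|Yu\|^2\lesssim S^2+S\|Yu\|$. It follows that $\|V_{ij}u\|\lesssim S$ for all $i,j$.

Next put $\tilde u(e,\eta)=u(e,\eta+\tau(e))$, and let $P$ be the symmetric operator $i\nabla_2-H_1\tau$. Since $H_2\tau=0$, the first equation becomes
\[
\nabla_1\tilde u+\p_\eta P\tilde u=\tilde h,
\]
where $\tilde h$ is the shifted transform of $(w+i)\cN\cU+\cG_1$. We have $[P,\nabla_1]=H_1^2\tau+i[\nabla_2,\nabla_1]$. So pairing with $\mu(\eta)P\tilde u$ gives
\[
\big(\mu(H_1^2\tau+i[\nabla_2,\nabla_1])\tilde u,\tilde u\big)-\big(\mu'P\tilde u,P\tilde u\big)=2\Re\big(\tilde h,\mu P\tilde u\big).
\]
The right side is at most $-(\mu'P\tilde u,P\tilde u)+(\jb\eta\mu\tilde h,\tilde h)$. By \eqref{eq:toep} and Lemma~\ref{lm:bern},
\[
(\jb\eta\mu\tilde h,\tilde h)\lesssim\|\jb\eta^{1/2}u\|^2+\cE^2\lesssim S\|u\|.
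\]
Finally, $V_{ij}\tilde u$ is the shift of $V_{ij}u+(V_{ij}\tau)\p_\eta u$, which has norm $\lesssim S$. So the term containing $[\nabla_2,\nabla_1]$ is also $\lesssim S\|u\|$. We conclude that $\kappa\|u\|^2\lesssim S\|u\|$.
\end{proof}

\section{Proof of the Main Estimate}\label{sec:step}

Fix a point $x_1$ near $0$ with $q(x_1)=b$, and put $\sigma_1=\sigma(x_1)$. We use $g$-normal coordinates centered at $x_1$ to define cutoffs and weights. For a frame $e$ near the fiber over $x_1$, let $e'=(x';e_1',\dots,e_n')$ be the point of its $H_2$-orbit whose base point is closest to $x_1$. Let $t$ be the flow time from $e'$ to $e$. These are smooth functions of $e$, and $H_2$ annihilates every function of $e'$. Also
\[
x'=x-(x\cdot e_2)e_2+O(|x|^2).
\]
Put $\lambda=\ell^{C_1}\La$, where $C_1\ge9$ is a constant fixed below.

\subsection{Analyticity in the velocity}

\begin{lemma}\label{lm:analytic}
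For frames with $|x|,|e_1-\sigma_1|\le\ell^4/2$ there is a function $Q(e,w)$, entire in $w$ and real for real $w$, with the following properties. For each $k$, its derivatives of order at most $k$ are bounded by $\La^{C_k}e^{C\La|\Im w|}$. For real $|w|\le\ell^4/2$, those of $Q-U$ are bounded by $\La^{C_k}e^{-\lambda/2}$.
\end{lemma}

\begin{proof}
Let $\gamma_1$ be the geodesic through $(x_1,\sigma_1)$. Choose a function $h$ of unoriented geodesics, $0\le h\le1$, equal to $1$ within distance $\ell^3$ of $\gamma_1$ and to $0$ beyond distance $2\ell^3$. Choose $\beta(w)\in[0,1]$ equal to $0$ for $|w|\le\ell^3$ and to $1$ for $|w|\ge2\ell^3$. Their $C^k$ norms can be taken to be $O(\ell^{-3k})$. Let $\log O$ be the regular function, real at $w=i$, such that
\[
\log|O|=\lambda\big(h(x,e_1+we_2)-\beta(w)\big),\qquad w\in\R .
\]
If $C_1$ is large, Lemma~\ref{lm:gauge} applies. We use it with $\alpha=\La$.

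Let $\chi(e)$ equal $1$ where $|x|\le\ell/2$ and $|e_1-\sigma_1|\le\ell$, with support where $|x|\le\ell$ and $|e_1-\sigma_1|\le2\ell$. Let $\chi_1(w)$ be a fixed even cutoff, equal to $1$ near $0$, with small support. Let $\cU$ have densities $u_0=\chi\chi_1\cB U$ and $u_1=0$.

The key point is that the cutoff errors do not see the large values of $O$. On $\supp(1-\chi_1)$ we have $\beta=1$, so $|O|\le1$. If $|e_1-\sigma_1|\ge\ell$, then $h\ne0$ forces $\beta=1$, so again $|O|\le1$. If $|x|\ge\ell/2$, then $h\neq0$ forces $q\le b$, because $q(\gamma_1(t))\le b-ct^2$. There $|U|\le e^{-\La^2/2}$ by \eqref{eq:gronwall}.

The source $\cB F$ is holomorphic in $\C_+$ with linear growth. So for $\eta<0$, the transform of $\chi_1\cB F$ equals that of $(\chi_1-1)\cB F$. Integrating by parts in $w$, we obtain for every $k$
\begin{equation}\label{eq:err1}
|\widehat\cG_j(\eta)|\le\La^{C_k}|\eta|^{-k}\quad(\eta\le-1),\qquad|\widehat\cG_j(\eta)|\le\La^Ce^\lambda\quad(\eta\in\R).
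\end{equation}

For $i\ge0$, apply Lemma~\ref{lm:energy} with $\La_i=2^i\La$ in place of $\La$, with $K$ a fixed constant, and with
\[
\tau=\La_i\big(\ell^{-2}(x'\cdot e_1')^2-3\big).
\]
On $\supp\chi$ we have $-3\La_i\le\tau\le-\La_i$, and we can take $\kappa=\ell^{-2}\La_i$ and $\tau_1=C\La_i$. Denote the resulting weight by $\mu^{(i)}$ and the norm of $\widehat\cU$ by $E_i$. Then
\[
(\La_i^2+\eta^2)\mu^{(i)}\le C\La_i^2\sum_{l\ge i}8^{l-i}\mu^{(l)}.
\]
To see this, use $\mu^{(l)}\ge1$ where $3\La_l\le-\eta<6\La_l$, and use the term $l=i+1$ for large positive $\eta$. By \eqref{eq:err1}, $\cE\le4^{-i}\La^C$. Therefore
\[
E_i\le4^{-i}\La^C+C\ell^2\sum_{l\ge i}2^{3(l-i)/2}E_l .
\]
The quantity $\sup4^iE_i$ is finite by \eqref{eq:env}, and for small $\ell$ the sum can be absorbed. Thus $E_0\le\La^C$. On $\{\chi=1\}$ we can therefore write
\begin{equation}\label{eq:split}
\chi_1\cB U=e^{-3i\La w}\Theta_++\Theta_-,
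\end{equation}
where $\Theta_+\in H^2(\C_+)$ has norm at most $e^{2\lambda}$, and $\Theta_-$ has norm at most $\La^C$ in $L^2(de\,dw)$.

Now restrict to $|x|,|e_1-\sigma_1|\le\ell^4$. Then $|O|=e^\lambda$ for real $|w|\le3\ell^4$. Let $\varpi$ be the convolution of $1_{[-2\ell^4,2\ell^4]}$ with the normalized Gaussian proportional to $e^{-9\La w^2}$. We have $|\cB^{-1}|\le e^{\lambda}|w+i|^\La$ on $\overline{\C_+}$, and $|\cB^{-1}|\le e^{-\lambda}$ for real $|w|\le3\ell^4$. Also $\varpi\le Ce^{-\La w^2}$ for real $|w|\ge3\ell^4$. Hence
\[
|\varpi\cB^{-1}|\le Ce^{-\lambda}\ \text{ on }\R,\qquad|\varpi\cB^{-1}|\le e^{C\La-c\La(\Re w)^2}\ \text{ for }0\le\Im w\le1 .
\]
Multiply \eqref{eq:split} by $\varpi\cB^{-1}$ and take the Fourier transform. In the term containing $\Theta_+$, shift the contour to $\Im w=1$. For a large constant $A$, we find that the transform of $\varpi\chi_1U$ has $L^2$ norm at most $\La^Ce^{-\lambda}$ on $\{\eta\le-A\La\}$. Replacing $e_2$ by $-e_2$ gives the same bound on $\{\eta\ge A\La\}$.

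Define $Q$ by applying to $\varpi\chi_1U$ a smooth, even, real Fourier multiplier, equal to $1$ for $|\eta|\le A\La$ and supported in $|\eta|\le2A\La$. Since $\varpi\chi_1=1+O(e^{-\lambda})$ for $|w|\le\ell^4$, interpolation completes the proof.
\end{proof}

\subsection{Continuation across the level set}

Let $\nu$ be the unit vector in the direction of $\nabla q(x_1)$. We now interchange the roles of the two frame vectors, and work near frames $e^0$ at $x_1$ with $e_1^0=\nu$ and $e_2^0=\sigma_1$. Put
\[
R=\ell^{-3C_1},\qquad\tau_0=R^{-3/2}\La,\qquad\La'=R^{-3}\La,\qquad\delta=R^{-C_2},
\]
where the large constant $C_2$ is fixed below. We will use frames with $|x|,|e-e^0|\le C\sqrt\delta$ and $|q-b|\le C\delta$. (Distances between frames refer to $e_1,e_2$ only.) Call a quantity \emph{small} if it is at most $\exp(-\La^c)$. We take $O=1$ and $\alpha=\La^{-1}$ in Lemma~\ref{lm:gauge}.

\smallskip
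\emph{Two approximate solutions.}
Lemma~\ref{lm:analytic} gives an entire approximation $Q(p)$ to $U(x,e_2+pe_1)$. Substitute $Q$ into \eqref{eq:john} and into \eqref{eq:U} without $E$. These equations have coefficients polynomial in $p$, so the errors are entire. They are at most $\La^Ce^{C\ell\lambda}$ on the disc $|p|\le\ell^{C_1+1}$, and at most $\La^Ce^{-\lambda/2}$ on its real diameter. By the two-constants theorem they are at most $e^{-c\lambda}$ for $|p|\le1/R$. The same bound holds for $Q$ itself where $q\le b$.

Set $U^\infty(w)=w^{\mathsf k}Q(1/w)$, and note that $|\cB w^{\mathsf k}|\le1$ on $\C_+$. On the half-annulus $R\le|w|\le2R$, $\Im w\ge0$, the function $\cB U^\infty$ solves the conjugated equations up to $e^{-c\lambda}$, and
\begin{equation}\label{eq:growth}
|\cB U^\infty|\le\La^C\exp(C\La R^{-2}\Im w).
\end{equation}

For real $|w|\le2R$, the geodesic with initial vector $e_1+we_2$ crosses $\{q=b\}$ transversally at a time $O(\delta)$. Let $\zeta^0$ solve \eqref{eq:zeta} with zero data at this crossing, and form $U^0$ from $\zeta^0$ as before. By Gronwall's inequality, $|\zeta^0|\le\e^8$. So $U^0$ satisfies \eqref{eq:john} and \eqref{eq:U}. In the same way, $\zeta^0$ is $O(R^Ce^{-\La^2})$ where $q\le b$, and so is $\zeta^0-\zeta$ for $|w|\ge R$. Hence $\cB(U^0-U^\infty)$ is $O(e^{-c\lambda})$ in $C^9$ for real $R\le|w|\le2R$.

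As a function of $w$, $\zeta^0$ satisfies $|\p_w^k\zeta^0|\le R^{C(k+1)}k!^s$. Interpolating between orders $0$ and $2k$ improves this by a factor $\e^4$, with a larger $C$. Gevrey norms are algebra norms, so
\begin{equation}\label{eq:gevU}
\big|\p_w^k\big((w+i)^{-\mathsf k}U^0\big)\big|\le R^{C(k+1)}k!^s .
\end{equation}

\smallskip
\emph{The functional.}
Choose $\chi_2\in C_c^\infty(\C)$ equal to $1$ for $|w|\le1$ and supported in $|w|\le2$. We require that $\chi_2(\bar w)=\overline{\chi_2(w)}$, that $\chi_2$ is Gevrey on $\R$, and that
\[
|\bar\p\chi_2|\le C\exp\big(-c|\Im w|^{-1/(s-1)}\big).
\]
Such a function is obtained from an almost analytic extension of a Gevrey cutoff \cite{Dyn}. Put $\chi_R(w)=\chi_2(w/R)$ and
\[
\cU_0(\varphi)=\int_\R\chi_R\,\cB U^0\varphi\,dw-2i\iint_{\C_+}\bar\p\chi_R\,\cB U^\infty\varphi\,dA .
\]
By Stokes' theorem, this expression vanishes if $\cB U^0$ and $\cB U^\infty$ are replaced by one holomorphic function. So the source $\cB F$ drops out when the first operator in \eqref{eq:ops} is applied to $\cU_0$. For the third operator, integration by parts produces the extra real density $(1+w^2)\chi_R'\,\cB(U^0-U^\infty)$, up to sign. Thus each operator in \eqref{eq:ops} maps $\cU_0$ to a functional with $N\le e^{-c\lambda}$. Also $N(\cU_0)\le e^{-c\lambda}$ where $q\le b$.

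We record two bounds, valid for both $\cU_0$ and $w\cU_0$:
\begin{equation}\label{eq:tail}
\int_{\eta\le-\tau_0/2}|\eta|^3|\widehat\cU_0|^2\,d\eta\ \text{ is small},\qquad|\widehat\cU_0(\eta)|\le\La^Ce^{2R(\eta_++\tau_0)}.
\end{equation}
The second follows from \eqref{eq:growth}, since $\La R^{-2}\ll\tau_0$. For the first, treat the two integrals in $\cU_0$ separately. The real integral is controlled by \eqref{eq:gevU}, after the regular factor $\cB(w+i)^{\mathsf k}$ is removed by \eqref{eq:toep}. The area integral is at most $\La^C\iint|\bar\p\chi_R|e^{-|\eta|\Im w/2}\,dA$, which is at most $\La^C\exp(-c|\eta|^{1/s})$.

\smallskip
\emph{The weight.}
Put $y=x'\cdot\nu/\delta$ and $z=\delta^{-3/2}(|x'|^2+|e'-e^0|^2)$, and define
\[
\tau=\tau_0\,(3e^{-y}-2-z).
\]
Consider the region $-2\le y\le3$, $z\le25$, $|t|\le2A\sqrt\delta$, where $A$ is a large constant. There $H_2\tau=0$ and $H_1y=(1+o(1))/\delta$. Also $H_1^2y=O(\delta^{-1})$ and $H_1^2z=O(\delta^{-3/2})$. Hence
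\[
|\tau|\le C\tau_0,\qquad H_1^2\tau\ge c\,\tau_0\delta^{-2},\qquad|V_{ij}\tau|\le C\tau_0\delta^{-3/4}.
\]
Taylor expansion along the geodesic from $x'$ to $x$ gives
\[
q-b=|dq(x_1)|\,\delta y+\tfrac12\nabla^2q(\sigma_1,\sigma_1)\,t^2+o(\delta).
\]
So $q\le b$ if $y\le-1$ or $|t|\ge A\sqrt\delta$. On the other hand, $\tau\le-\tau_0$ if $y\ge2$ or $z\ge24$.

Let $\chi$ be a cutoff supported in this region, equal to $1$ where $-1\le y\le2$, $z\le24$ and $|t|\le A\sqrt\delta$. Apply Lemma~\ref{lm:energy} to $\cU=\chi\cU_0$, with $\La'$ in place of $\La$ and $K=CR^3$.

We check that $\cE$ is small. By \eqref{eq:env}, a functional supported in $|w|\le2R$ with $N\le e^{-c\lambda}$ contributes at most
\[
\La^C\exp(-c\lambda+CR\tau_0+CR^2\La').
\]
This is small because $R^{-1/2}\La\ll\lambda$. It accounts for the errors in the equations, and for the cutoff errors where $q\le b$. The remaining cutoff errors lie where $\tau\le-\tau_0$. There the range $\eta\le-\tau_0/2$ is handled by the first bound in \eqref{eq:tail}. For $\eta\ge-\tau_0/2$ we have
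\[
(\eta-\tau)^2/\La'\ge R^{3/2}(\eta_++\tau_0)/4,
\]
which dominates the growth in the second bound. So $\cE$ is small.

In the same way, \eqref{eq:tail} shows that $\|\jb\eta u\|\le C\tau_0\|u\|$ up to a small error. The lemma therefore gives
\[
\|u\|\le CR^C\delta^{5/4}\|u\|+\text{small}.
\]
The exponent $C$ here does not depend on $C_2$. We fix $C_2$ so large that the first term is absorbed. Then $\|u\|$ is small.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Take the component $j=1$ of $\cU$, multiply by $\e\La B^{-1}$, and keep the $\omega$-part. By \eqref{eq:toep} and Lemma~\ref{lm:bern}, the transform of the result and its $\eta$-derivative have small norm. Where $|x|,|e-e^0|\le\delta/10$ we have $\chi=1$ and $\tau>0$, so the weight is at least $1$ for $\eta\le0$. Hence the value at $\eta=0$ is small in $L^2$ over these frames. That value is
\[
\int_\R\chi_R\,\omega^0\,dw-2i\iint_{\C_+}\bar\p\chi_R\,Q_\omega(1/w)\,dA,
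\]
where $Q_\omega$ is the multiple of a component of $Q$ which approximates $\omega(x,e_2+pe_1)$. The first term is real. By reflection and the residue theorem, the imaginary part is
\begin{equation}\label{eq:residue}
-\iint_\C\bar\p\chi_R\,Q_\omega(1/w)\,dA=\pi\,Q_\omega'(0).
\end{equation}
So the derivative of $\omega(x,\cdot)$ at $e_2$ in the direction $e_1$ is small in $L^2$.

Here $e_1$ ranges over a cap of radius $c\delta$ in the unit sphere of $e_2^\perp$, and $\omega$ is homogeneous of degree $0$. By interpolation, $\nabla_v\omega$ is small on a ball of radius $c\delta$ about $(x_1,\sigma_1)$. Since $\omega(x,\sigma(x))=0$, the function $\omega$ is small on a smaller such ball, and so are its first two derivatives. By \eqref{eq:zeta}, $f(v,v)=X^2\omega+O(|\zeta|)$ is small there. As $f(v,v)$ is quadratic in $v$, $f$ is small within distance $c\delta$ of $x_1$.

For $C_0$ large, as $x_1$ varies these balls cover $\supp f\cap\{b\le q\le b+\ell^{C_0}\}$. This proves the proposition.
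\end{proof}

\subsection{The linear problem}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $I_mf=0$ with $f$ real. On the set $\cW$ from the proof of Theorem~\ref{thm:main}, let $u$ be the integral of $f$ from the point of entry. Extend $u$ homogeneously of degree $m-1$, so that $Xu=f$. Say that $u$ is geometric at a vector if near that vector it is a symmetric $(m-1)$-tensor (zero if $m=0$).

Near each point of $\p M$, $f$ is the symmetrized derivative of a tensor vanishing on $\p M$. This is local s-injectivity at a strictly convex boundary point \cite{UV,SUV1,dHUZ,TT}. So $u$ is geometric along short geodesics, and near both ends of every boundary-to-boundary geodesic.

The proof of Proposition~\ref{prop:closed} applies with germs of tensors in place of germs of isometries. Instead of pulling back by $\psi$, we subtract the tensor which has the same $(m-1)$-jet in $v$ as $u$ at $\sigma_0(x)$. We are reduced to the following analog of Proposition~\ref{prop:local}: if $u$ and $f$ vanish over $\{r\le0\}$, then $u$ is geometric at $(0,v_0)$.

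To prove it, repeat the two preceding subsections with $q=r$, $b=0$, $x_1=0$ and $\sigma_1=v_0$. Keep $\ell$ small and fixed, and let $\La\to\infty$. Take $U=u$, $\cA=0$, $F=f$, $E=0$ and $\cB=O\,(w+i)^{1-m}$. Let $U^0$ be the integral of $f$ from $\{r=0\}$. No smallness of $U$ is needed, since $\cN=0$.

Gevrey regularity now enters only through \eqref{eq:gevU}, in the first bound of \eqref{eq:tail}. For smooth $U^0$ that bound is $O(\La^{-\infty})$, and we use this as the meaning of ``small''. The residue \eqref{eq:residue} becomes $\pi$ times the coefficient of $1/w$ in $w^{m-1}Q(1/w)$, that is, $\pi Q^{(m)}(0)/m!$. In the limit we obtain
\[
\p_p^m\,u(x,e_2+pe_1)\big|_{p=0}=0
\]
for all frames near $e^0$. By polynomial dependence on $e_1$ and homogeneity, $\nabla_v^mu=0$ near $(0,v_0)$. This proves the local statement.

As in the proof of Theorem~\ref{thm:main}, $u$ is geometric on a dense subset of $\cW$. So $\nabla_v^mu=0$ on $\cW$. The fibers of $\cW$ are connected, so $u$ is a smooth tensor on the interior whose symmetrized derivative is $f$. Near $\p M$, this tensor is determined by the values of $u$ on vectors close to the inward normal. Hence it is smooth up to $\p M$ and vanishes there.
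\end{proof}

\end{document}
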